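\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[a4paper]{geometry}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\YY}{\mathbb{Y}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\re}{Re}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}

\title{Approximating finite energy flows by ancient Navier--Stokes solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\begin{abstract}
We study the range of the solution operator of the unforced Navier--Stokes equations in $\RR^{3}$. We construct a finite energy version of a decaying Kolmogorov flow, and use its instability to release a prescribed velocity field after a fixed delay. It follows that the range is dense in the energy space at every positive time, which is the Bardos--Tartar conjecture for the whole space in dimension three. In fact every smooth divergence free field of finite energy can be approximated by the final value of a smooth finite energy solution which exists for all negative times.
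\end{abstract}

The Bardos--Tartar problem asks whether the solution operator of the Navier--Stokes equations
\begin{equation}\label{eqn:NS}
\D_{t}u-\Delta u+\PP\div(u\otimes u)=0,\qquad \div u=0,
\end{equation}
has dense range in the energy space at every positive time. Here $\PP$ is the Leray projection. For a linear parabolic equation, density of the range is dual to backward uniqueness. For a nonlinear one it can fail badly: at a fixed positive time, all mean zero periodic solutions of the viscous Burgers equation lie in one bounded set.

We consider \eqref{eqn:NS} on $\RR^{3}$. Let $H$ be the Fr\'echet space of real divergence free fields in $H^{\infty}=\bigcap_{s}H^{s}(\RR^{3})$. Each $v\in H$ is the initial value of a unique maximal solution $t\mapsto S(t)v$ in $C([0,T_{v});H)$. The range at time $\tau$ is
\[\R_{\tau}=\{S(\tau)v:\ v\in H,\ T_{v}>\tau\}.\]
Our main result is the following.

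\begin{thm}\label{thm:density}
For every $v\in H$, $s\geq0$ and $\delta>0$ there is a solution $u\in C((-\infty,0];H)$ of \eqref{eqn:NS} with
\[\|u(0)-v\|_{H^{s}}<\delta.\]
In particular, for every $\tau>0$ the set $\R_{\tau}$ is dense in $H$, and hence in the space of divergence free fields in $L^{2}(\RR^{3})$.
\end{thm}

No assumption on global regularity is made. By continuous dependence on the data, every solution in $C([0,\tau];H)$ is a limit of restrictions of solutions on $(-\infty,\tau]$.

The question goes back to the paper \cite{BT} on backward uniqueness. For periodic flows in two dimensions, Constantin, Foias, Kukavica and Majda \cite{CFKM} showed that the values of the solutions which extend to all negative times are dense for the weaker norm of $H^{-1}$. Refinements, and the corresponding problem for other equations, are studied in \cite{Dascaliuc,GuoTiti,Vukadinovic}. Recently Barnes, Liew and Titi \cite{BLT} have proved the conjecture for a class of hyperviscous equations which includes the Navier--Stokes equations.

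To our knowledge the problem for finite energy flows in $\RR^{3}$ has remained open. The method of \cite{CFKM} bounds the ratio of enstrophy to energy, and it rests on the two-dimensional enstrophy identity and on gaps in the Stokes spectrum. Neither is available here. Moreover, the shear flows which give explicit ancient solutions on a torus have infinite energy in $\RR^{3}$. We do not treat walls or external forces.

Theorem \ref{thm:density} follows by iterating a statement which lengthens the past of a solution by a fixed proportion. We write $\langle\xi\rangle=(1+|\xi|^{2})^{1/2}$ and
\[|f|_{s}=\int\langle\xi\rangle^{s}|\hat f(\xi)|\,d\xi,\qquad \|f\|_{*}=|f|_{-1}+\|f\|_{H^{-1}}.\]

\begin{thm}\label{thm:gain}
For every $\tau>0$, each element of $\R_{\tau}$ is a limit, in the norm $\|\cdot\|_{*}$, of elements of $\R_{101\tau/100}$.
\end{thm}

The proof of Theorem \ref{thm:gain} has three ingredients. The first is the decaying Kolmogorov flow $Ne^{-N^{2}t}\sin(Nx_{2})e_{1}$. It is very large and very unstable for $t<0$, so it turns a minute perturbation at time $-\tau/100$ into a slowly modulated wave near time $0$. Both then decay, and the Reynolds stress of the wave leaves a low frequency field behind. A monotone quadratic functional gives a lower bound for the growth of the perturbation. This bound is more than half of the general upper bound, so that quadratic errors do no harm.

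The second is a truncation of this flow to finite energy. If $A=e^{\tau N^{2}/100}$, errors are amplified by a factor which is exponential in $A$. On the other hand the truncated flow must occupy a volume which is only polynomial in $A$, since it has to be dissipated by time $\tau$. We therefore solve away the truncation errors to order about $A$, keeping track of the frequencies and the spatial decay at each step.

The third is a saturation argument, which passes from the special fields obtained in this way to all fields.

Several of the tools are borrowed. The continued fraction for the Kolmogorov flow is due to Meshalkin and Sinai \cite{MS}, see also \cite{FSV}, and the form $Q$ below is Arnold's \cite{AK}. Solutions are built along an instability by comparing growth rates as in \cite{Grenier,ABC}. Slow variation in one direction was exploited in \cite{CG}. The generation of low frequencies by oscillating data appears in \cite{BP}, and with a rank one decomposition of the stress in \cite{Palasek}. The saturation is in the spirit of \cite{AS}.

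\section{Preliminaries}
The Fourier transform is normalised so that $\|f\|_{L^{\infty}}\leq|f|_{0}$ and $|fg|_{0}\leq|f|_{0}|g|_{0}$. Note that $\|f\|_{*}\leq C\|f\|_{H^{1}}$ and that $\PP$ is bounded for $\|\cdot\|_{*}$. We use the classical local theory \cite{CF,MB}: a solution in $C([0,T];H^{3})$ lies in $H$ for $t>0$, and it can be continued as long as $\int\|u\|_{L^{\infty}}^{2}dt$ is finite. The first lemma is a variant of the estimate of Lei and Lin \cite{LeiLin}.

\begin{lem}\label{lem:physical}
Let $v\in H$ and $T_{v}>\tau$. Let $Z_{n}\in C([0,\tau];H)$ solve the heat equation, let $v_{n}\in H$, and suppose that
\[\|v_{n}-v-Z_{n}(0)\|_{*}+\int_{0}^{\tau}\big(|Z_{n}|_{0}^{2}+\|\PP\div(Z_{n}\otimes Z_{n})\|_{*}\big)\,dt\to0.\]
Then $T_{v_{n}}>\tau$ for large $n$, and $\|S(t)v_{n}-S(t)v-Z_{n}(t)\|_{*}\to0$ uniformly on $[0,\tau]$. If $Z_{n}=0$, then also $S(\tau)v_{n}\to S(\tau)v$ in $H$.
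\end{lem}
\proof
Put $y=S(t)v+Z_{n}$ and $e=S(t)v_{n}-y$. Then
\[\D_{t}e-\Delta e=-\PP\div(y\otimes e+e\otimes y+e\otimes e)-f,\]
where $f=\PP\div(Z_{n}\otimes Z_{n}+Z_{n}\otimes S(t)v+S(t)v\otimes Z_{n})$. The last two terms of $f$ are bounded by $C|Z_{n}|_{0}$ in $\|\cdot\|_{*}$, so $\int\|f\|_{*}dt\to0$. We have
\[\tfrac{d}{dt}|e|_{-1}+|e|_{1}\leq|e|_{-1}+C(|y|_{0}+|e|_{0})|e|_{0}+|f|_{-1},\qquad|e|_{0}^{2}\leq|e|_{-1}|e|_{1}.\]
As long as $|e|_{-1}$ is small this gives
\[\tfrac{d}{dt}|e|_{-1}+\tfrac12|e|_{1}\leq C(1+|y|_{0}^{2})|e|_{-1}+|f|_{-1}.\]
By Gr\"onwall's lemma $\sup|e|_{-1}+\int|e|_{0}^{2}dt\to0$. Hence $\int\|S(t)v_{n}\|_{L^{\infty}}^{2}dt$ is bounded, and $T_{v_{n}}>\tau$. Next,
\[\tfrac{d}{dt}\|e\|_{H^{-1}}^{2}+\|e\|_{L^{2}}^{2}\leq C(1+|y|_{0}^{2}+|e|_{0}^{2})\|e\|_{H^{-1}}^{2}+2\|f\|_{H^{-1}}\|e\|_{H^{-1}},\]
so $\sup\|e\|_{H^{-1}}^{2}+\int\|e\|_{L^{2}}^{2}dt\to0$.

If $Z_{n}=0$, then $u=S(t)v_{n}$ is bounded in $L^{2}_{t}L^{2}_{x}\cap L^{2}_{t}L^{\infty}_{x}$. The inequalities
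\[\tfrac{d}{dt}\|\nabla^{k}u\|_{L^{2}}^{2}+\|\nabla^{k+1}u\|_{L^{2}}^{2}\leq C_{k}\|u\|_{L^{\infty}}^{2}\|\nabla^{k}u\|_{L^{2}}^{2}\]
then bound $u(\tau)$ in every $H^{k}$, by induction on $k$. Interpolation gives the last claim.
\endproof

We describe oscillating solutions by doubling the variables, as in \cite{Schochet}. Let $\YY$ be a flat three-dimensional torus, and consider functions $f(y,X)$ on $\YY\times\RR^{3}$, with Fourier variables $(l,k)$. We write $\|f\|_{m}$ for the norm of $H^{m}(\YY\times\RR^{3})$ and $\overline f$ for the mean over $y$. For $N\geq1$ put $f^{N}(x)=f(Nx,x)$. Then
\begin{equation}\label{eqn:restriction}
\|f^{N}\|_{*}\leq C\|f\|_{5},\qquad\text{and}\qquad\|f^{N}\|_{*}\leq CN^{-1}\|f\|_{5}\quad\text{if }\overline f=0.
\end{equation}
Indeed, write $f=\sum_{l}e^{il\cdot y}f_{l}(X)$. Then $\sum_{l}\|f_{l}\|_{H^{3}}\leq C\|f\|_{5}$, and $\langle Nl+k\rangle^{-1}\leq CN^{-1}\langle k\rangle$ for $l\neq0$. In the same way $\|f^{N}\|_{H^{3}}\leq C_{N}\|f\|_{5}$.

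For $0\leq\eps\leq1$ let $\nabla^{\eps}=\nabla_{y}+\eps\nabla_{X}$, and let $\Delta^{\eps}$, $\div^{\eps}$ and $\PP^{\eps}$ be the associated operators. Thus $\PP^{\eps}$ projects each Fourier coefficient orthogonally to $\xi=l+\eps k$, and is the identity where $\xi=0$. Put
\[B^{\eps}(f,g)=\PP^{\eps}(f\cdot\nabla^{\eps}g),\qquad\N^{\eps}(u)=\D_{t}u-\Delta^{\eps}u+B^{\eps}(u,u).\]
We call $u$ an \emph{$\eps$-solution} if $\div^{\eps}u=0$ and $\N^{\eps}(u)=0$. If $\eps=1/N$ and $u\in C_{t}H^{5}$ is an $\eps$-solution, then $Nu(N^{2}t)^{N}$ solves \eqref{eqn:NS} and lies in $C_{t}H^{3}$. A $0$-solution is a family of Navier--Stokes flows on $\YY$ with parameter $X$. If $\eps>0$, $\div^{\eps}V=0$ and $V+p$ is an $\eps$-solution, then averaging gives
\begin{equation}\label{eqn:mean}
(\D_{t}-\eps^{2}\Delta_{X})\overline p=-\eps\,\PP\div_{X}\overline{(V\otimes p+p\otimes V+p\otimes p)}-\overline{\N^{\eps}(V)}.
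\end{equation}

Throughout the paper
\[a=a(t)=e^{-t},\qquad U=a\sin y_{2}\;e_{1},\qquad\alpha=3/5.\]
Whenever $U$ occurs, $\YY$ is the torus with periods $2\pi/\alpha$, $2\pi$, $2\pi$. Note that $\int_{s}^{t}a=a(s)-a(t)$.

\begin{lem}\label{lem:stability}
Let $m\geq5$, $\beta>1/2$ and $K>0$. There is a constant $C_{*}$, independent of $\eps$, $t_{0}$ and $t_{1}$, with the following property. Let $\tilde u$ be a bounded field on $[t_{0},t_{1}]\times\YY\times\RR^{3}$ with $\div^{\eps}\tilde u=0$. Suppose that, for some function $\chi(X)$ with $|\chi|\leq1$,
\[|\D^{\gamma}\tilde u-\chi\,\D^{\gamma}U|\leq h(t)\quad(1\leq|\gamma|\leq m+1),\qquad\int_{t_{0}}^{t_{1}}h\,dt\leq K,\]
where $\D^{\gamma}$ is a derivative in $(y,X)$. Let $r_{0}\in H^{m}$ with $\div^{\eps}r_{0}=0$, and put
\[\rho(t)=e^{\beta(a(t_{0})-a(t))}\|r_{0}\|_{m}+\int_{t_{0}}^{t}e^{\beta(a(s)-a(t))}\|\N^{\eps}(\tilde u)(s)\|_{m}\,ds.\]
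If $C_{*}\int_{t_{0}}^{t_{1}}\rho\,dt\leq1$, then the $\eps$-solution with $u(t_{0})=\tilde u(t_{0})+r_{0}$ exists on $[t_{0},t_{1}]$, and $\|u-\tilde u\|_{m}\leq C_{*}\rho$.

If $\chi=0$ the torus $\YY$ may be arbitrary. The statement also holds for fields which do not depend on $X$, with norms taken over $\YY$.
\end{lem}
\proof
The difference $r=u-\tilde u$ solves
\[\D_{t}r-\Delta^{\eps}r+B^{\eps}(\tilde u+r,r)+B^{\eps}(r,\tilde u)=-\N^{\eps}(\tilde u).\]
Local existence and continuation in $H^{m}$ follow from the energy method, as for the Euler equations \cite{MB}, since $H^{m}\subset W^{1,\infty}$. So we need only an a priori estimate. We use the norm
\[\|r\|^{2}=\sum_{|\gamma|\leq m}\delta^{2\gamma_{*}}\|\D^{\gamma}r\|_{L^{2}}^{2},\]
where $\gamma_{*}$ is the number of $y_{2}$-derivatives in $\D^{\gamma}$. Apply $\D^{\gamma}$ to the equation and pair with $\delta^{2\gamma_{*}}\D^{\gamma}r$. The projection and the leading transport term drop out, and the viscous term has a good sign. The terms coming from $B^{\eps}(r,r)$ are at most $C\|r\|^{3}$. Every other term contains a derivative of $\tilde u$, which we replace by $\chi$ times that of $U$ at the cost of $Ch\|r\|^{2}$.

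The leading part of $B^{\eps}(r,\tilde u)$ then contributes
\[\Big|\int\chi\,a\cos y_{2}\;\D^{\gamma}r_{2}\,\D^{\gamma}r_{1}\Big|\leq\frac a2\|\D^{\gamma}r\|_{L^{2}}^{2}.\]
In the remaining terms at least one of the $y_{2}$-derivatives of $\D^{\gamma}$ falls on $U$. As $U\cdot\nabla^{\eps}$ contains no $y_{2}$-derivative, these terms add up to at most $C_{m}\delta a\|r\|^{2}$. Choosing $\delta$ small we obtain
\[\tfrac{d}{dt}\|r\|\leq(\beta a+Ch+C\|r\|)\|r\|+\|\N^{\eps}(\tilde u)\|.\]
Thus $\|r\|_{m}\leq C(K)\rho$ as long as $\int\|r\|_{m}dt\leq1$, and the lemma follows with $C_{*}=2C(K)$.
\endproof

\begin{lem}\label{lem:consistency}
Let $I$ be a compact interval, and let $V^{0}$ be $0$ or $U$. Let $V^{\eps}$ be fields with $\div^{\eps}V^{\eps}=0$. Suppose that, uniformly on $I$, they are bounded in $C^{6}$ and converge to $V^{0}$ in $C^{6}$ on compact sets as $\eps\to0$, and that $\N^{\eps}(V^{\eps})\to0$ in $L^{1}(I;H^{5})$. Let $P\in C^{1}(I;H^{\infty})$ be such that $\overline P=0$ and $V^{0}+P$ is a $0$-solution. Then $\PP^{\eps}P\to P$ in $C(I;H^{\infty})$, and $\N^{\eps}(V^{\eps}+\PP^{\eps}P)\to0$ in $L^{1}(I;H^{5})$.
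\end{lem}
\proof
For $l\neq0$ the symbol of $\PP^{\eps}$ converges pointwise and boundedly to that of $\PP^{0}$. Hence $\PP^{\eps}f\to\PP^{0}f$ in $H^{m}$ whenever $f\in H^{m}$ and $\overline f=0$. This proves the first claim. It also shows that $\N^{\eps}(V^{\eps}+\PP^{\eps}P)-\N^{\eps}(V^{\eps})=\PP^{\eps}g^{\eps}$, where $g^{\eps}$ converges in $C(I;H^{5})$ to
\[g=\D_{t}P-\Delta_{y}P+V^{0}\cdot\nabla_{y}P+P\cdot\nabla_{y}V^{0}+P\cdot\nabla_{y}P.\]
This is a gradient in $y$, so $\overline g=0$ and $\PP^{\eps}g\to\PP^{0}g=0$.
\endproof

\section{The decaying Kolmogorov flow}
Consider complex fields
\begin{equation}\label{eqn:mode}
w=e^{i\alpha y_{1}}\sum_{n\in\ZZ}w_{n}e^{iny_{2}},\qquad\|w\|_{(s)}^{2}=\sum_{n}\lambda_{n}^{s}|w_{n}|^{2},\qquad\lambda_{n}=\alpha^{2}+n^{2}.
\end{equation}
We use the same norms for scalar sequences. The linearisation at $U$ is
\[\LL_{0}w=\D_{t}w-\Delta_{y}w+B^{0}(U,\PP^{0}w)+B^{0}(\PP^{0}w,U).\]
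It acts separately on three parts of $w$. On gradients it is the heat operator, and on the $e_{3}$-component it is $\D_{t}-\Delta_{y}+U\cdot\nabla_{y}$. A divergence free field with vanishing third component will be called \emph{planar}. Such a field is determined by the coefficients $\omega_{n}$ of $-\Delta_{y}(w\cdot e_{2})$, and $\|\omega\|_{(s-1)}=\alpha\|w\|_{(s)}$. In these coordinates $\LL_{0}w=f$ is the Orr--Sommerfeld equation
\begin{equation}\label{eqn:OS}
\dot\omega_{n}=-\lambda_{n}\omega_{n}+a(M\omega)_{n}+g_{n},\qquad(M\omega)_{n}=\frac\alpha2(\theta_{n+1}\omega_{n+1}-\theta_{n-1}\omega_{n-1}),
\end{equation}
where $\theta_{n}=1-1/\lambda_{n}$ and $g$ corresponds to $f$. Note that $\theta_{0}<0$, while $9/34\leq\theta_{n}<1$ for $n\neq0$.

\begin{lem}\label{lem:eigenvalue}
There are a number $\sigma>1/4$ and a real, exponentially decaying sequence $\phi$ with $\phi_{0}\phi_{1}\neq0$ and $M\phi=\sigma\phi$.
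\end{lem}
\proof
For $\sigma>0$ put $c_{n}=2\sigma/(\alpha\theta_{n})$. Since $c_{n}\geq2\sigma/\alpha$ for $n\geq1$, the continued fractions $r_{n}=1/(c_{n}+r_{n+1})$, $n\geq1$, converge. They are positive and continuous in $\sigma$, and $r_{n}r_{n+1}\leq(1+c_{n}c_{n+1})^{-1}$. Let $f_{0}=1$, $f_{-n}=r_{1}\cdots r_{n}$, $f_{n}=(-1)^{n}f_{-n}$, and $\phi_{n}=f_{n}/\theta_{n}$. This sequence decays exponentially.

The equation $M\phi=\sigma\phi$ reads $c_{n}f_{n}=f_{n+1}-f_{n-1}$. It holds for $n\neq0$, and for $n=0$ it says that $r_{1}=-c_{0}/2$. At $\sigma=1/4$ we have $-c_{0}/2=15/64$, $c_{1}=85/27$ and $c_{2}=545/504>1$. So
\[r_{1}>\frac{1}{c_{1}+1}=\frac{27}{112}>\frac{15}{64}=-\frac{c_{0}}{2}.\]
As $\sigma\to\infty$ we have $r_{1}\to0$ and $-c_{0}\to\infty$. Hence there is a root $\sigma>1/4$.
\endproof

We now fix $\beta$, $\mu$ and $\mu_{1}$ with
\[\tfrac12<\beta<2\mu<1,\qquad\mu<\mu_{1}<\sigma.\]
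For fields of the form \eqref{eqn:mode} on an interval $[t_{0},t_{*}]$ we define Hilbert spaces $\X$ and $\Y$ by
\[\|w\|_{\X}^{2}=\int e^{2\mu a}\big(a\|w\|_{(7)}^{2}+\|w\|_{(8)}^{2}\big)dt,\qquad\|f\|_{\Y}^{2}=\int e^{2\mu a}a^{-1}\|f\|_{(7)}^{2}\,dt.\]

\begin{lem}\label{lem:linear}
There is a $t_{*}\leq0$ with the following properties.

\textup{(i)} For every $t_{0}<t_{*}$ there is a linear operator $G$ with $\LL_{0}Gf=f$ on $[t_{0},t_{*}]$ and
\[\|Gf\|_{\X}+\sup_{t}e^{\mu a}\|Gf\|_{(7)}\leq C\|f\|_{\Y},\]
where $C$ does not depend on $t_{0}$.

\textup{(ii)} On $(-\infty,t_{*}]$ there are a planar solution $w^{0}$ of $\LL_{0}w^{0}=0$ and a positive function $z(t)$ such that
\[\mu_{1}az\leq\dot z\leq Caz,\qquad\|w^{0}\|_{(s)}\leq C_{s}z\quad(s\geq0),\qquad\|w^{0}\cdot e_{2}\|_{(0)}\geq z/C.\]
In particular $z\leq Ce^{-\mu_{1}a}$, and $\|w^{0}\|_{\X}$ is bounded independently of $t_{0}$.
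\end{lem}
\proof
The operator $M$ is skew for the Hermitian form $Q(\omega,\omega')=\sum\theta_{n}\omega_{n}\overline{\omega'_{n}}$. We write $Q(\omega)=Q(\omega,\omega)$. Let $\phi^{e}$ and $\phi^{o}$ be the parts of $\phi$ supported on the even and on the odd indices. Then $\phi_{\pm}=\phi^{e}\pm\phi^{o}$ satisfy $M\phi_{\pm}=\pm\sigma\phi_{\pm}$. Skewness gives $Q(\phi)=0$, and so $Q(\phi^{e})=-Q(\phi^{o})<0$. Every $\omega\in\ell^{2}$ can therefore be written as
\[\omega=z\phi_{+}+z'\phi_{-}+\omega_{c},\]
with $\omega_{c}$ orthogonal to $\phi_{\pm}$ for $Q$. The coordinates $z$ and $z'$ are pairings of $\omega$ with exponentially decaying sequences. Write $\omega_{c}=\omega'+\zeta\phi^{e}$ with $\omega'_{0}=0$. Then
\[Q(\omega_{c})=Q(\omega')+|\zeta|^{2}|Q(\phi^{e})|\geq c\|\omega_{c}\|_{(0)}^{2}.\]

For a solution of \eqref{eqn:OS} we have
\begin{gather*}
|\dot z-\sigma az|+|\dot z'+\sigma az'|\leq C(\|\omega\|_{(0)}+\|g\|_{(0)}),\\
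\tfrac{d}{dt}Q(\omega_{c})\leq-2\|\omega\|_{(1)}^{2}+C\|\omega\|_{(0)}(\|\omega\|_{(0)}+\|g\|_{(0)}).
\end{gather*}
In the second line we used $\re Q(M\omega,\omega_{c})=0$ and $\theta_{n}\lambda_{n}=\lambda_{n}-1$. Put $\Phi=|z|^{2}-|z'|^{2}-Q(\omega_{c})$. Since $\dot a=-a$ and $0<\mu<\sigma$, it follows that, if $a(t_{*})$ is large enough,
\begin{equation}\label{eqn:monotone}
\tfrac{d}{dt}(e^{2\mu a}\Phi)\geq e^{2\mu a}\big[c(a\|\omega\|_{(0)}^{2}+\|\omega\|_{(1)}^{2})-Ca^{-1}\|g\|_{(0)}^{2}\big]\qquad(t\leq t_{*}).
\end{equation}
Moreover $M$ is the sum of a skew-adjoint difference operator and an operator of order $-2$. So for $s\geq1$
\begin{equation}\label{eqn:higher}
\tfrac12\tfrac{d}{dt}\|\omega\|_{(s)}^{2}+\|\omega\|_{(s+1)}^{2}\leq\big(C_{s}a\|\omega\|_{(s-1)}+\|g\|_{(s)}\big)\|\omega\|_{(s)}.
\end{equation}

We begin with (ii). Take $g=0$ and $\omega(t_{0})=\phi_{+}$. The solution is real, and $\Phi>0$ by \eqref{eqn:monotone}. Hence $z>0$, $\|\omega\|_{(0)}\leq Cz$ and $\dot z=(\sigma a+O(1))z$. After decreasing $t_{*}$ this gives $\mu_{1}az\leq\dot z\leq Caz$. By \eqref{eqn:higher} and induction on $s$ we get $\frac{d}{dt}\|\omega\|_{(s)}\leq C_{s}\dot z$, and so $\|\omega\|_{(s)}\leq C_{s}z$. Also $z\leq C\|\omega\|_{(-2)}=C\|w\cdot e_{2}\|_{(0)}$. Normalise by $z(t_{*})=1$ and let $t_{0}\to-\infty$ along a subsequence. This gives $w^{0}$.

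For (i), consider first the planar part. Solve \eqref{eqn:OS} with zero data at $t_{0}$, and add the multiple of the homogeneous solution above which makes $z(t_{*})=0$. Then $\omega(t_{0})=z(t_{0})\phi_{+}$ and $\Phi(t_{*})\leq0$. Integrating \eqref{eqn:monotone} gives
\[e^{2\mu a(t_{0})}|z(t_{0})|^{2}+\int e^{2\mu a}a\|\omega\|_{(0)}^{2}\,dt\leq C\int e^{2\mu a}a^{-1}\|g\|_{(0)}^{2}\,dt.\]
From \eqref{eqn:higher} we obtain
\[\tfrac{d}{dt}\big(e^{2\mu a}\|\omega\|_{(s)}^{2}\big)+e^{2\mu a}\big(\mu a\|\omega\|_{(s)}^{2}+2\|\omega\|_{(s+1)}^{2}\big)\leq C_{s}e^{2\mu a}\big(a\|\omega\|_{(s-1)}^{2}+a^{-1}\|g\|_{(s)}^{2}\big).\]
Using this for $s=1,\dots,6$ proves the estimate. The other two parts are solved with zero data at $t_{0}$. They satisfy \eqref{eqn:higher} for all $s\geq0$, with $C_{0}=0$, and the same induction applies.
\endproof

\begin{lem}\label{lem:family}
There is a family $W_{\eta}(t,y_{1},y_{2})$, $\eta\in\RR$, of planar Navier--Stokes flows on $\RR\times\YY$ with mean zero, which is smooth in $(\eta,t,y)$ and has $W_{0}=U$. For every derivative $\D$ in $(\eta,y)$, including the identity, and for $\eta$ in a bounded set,
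\begin{equation}\label{eqn:family}
|\D(W_{\eta}-U-\eta\re w^{0})|\leq Ce^{-2\mu a}\quad(t\leq t_{*}),\qquad|\D W_{\eta}|\leq Ce^{-ct}\quad(t\geq t_{*}).
\end{equation}
The symmetric matrix
\[F(\eta)=\int_{-\infty}^{\infty}\overline{(W_{\eta}\otimes W_{\eta}-U\otimes U)}\,dt\]
is smooth in $\eta$ and satisfies $F(0)=0$, $F(\eta)e_{3}=0$, and $F_{22}(\eta)\to\infty$ as $\eta\to\infty$.
\end{lem}
\proof
Apply Lemma \ref{lem:stability} on $\YY$ with $\eps=0$, $r_{0}=0$ and $\tilde u=U+\eta\re w^{0}$. Put $g=|\eta|z$. The function $g/a$ is nondecreasing, and $g(s)\leq g(t)e^{-\mu(a(s)-a(t))}$ for $s\leq t$. We may take $h=Cg$, and $\|\N^{0}(\tilde u)\|_{m}\leq Cg^{2}$. Because $\beta<2\mu$, it follows that
\[\int_{t_{0}}^{t}h\leq Cg/a,\qquad\rho\leq Cg^{2}/a,\qquad\int_{t_{0}}^{t}\rho\leq Cg^{2}/a^{2}.\]
Letting $t_{0}\to-\infty$ along a subsequence, we find a planar solution of mean zero, independent of $y_{3}$, with
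\begin{equation}\label{eqn:quadratic}
\|W_{\eta}-U-\eta\re w^{0}\|_{H^{m}(\YY)}\leq Cg^{2}/a\qquad\text{when }t\leq t_{*}\text{ and }g\leq c_{0}a.
\end{equation}
Here $C$ and $c_{0}$ depend only on $m$. It is the only solution with $W-U-\eta\re w^{0}=O(e^{-2\mu a})$ in $C^{1}$. Indeed, the $L^{2}$ norm of the difference of two such solutions grows at a rate of at most $a/2+Ce^{-\mu a}$, and $2\mu>1/2$.

Now repeat the construction on $\YY\times\RR^{3}$, with $\eta$ replaced by a function $\eta(X)\in C_{c}^{\infty}$ which equals $X_{1}$ on a large ball. By uniqueness the result is $W_{\eta(X)}$. As $m$ is arbitrary, this gives the smoothness in $\eta$ and the first bound in \eqref{eqn:family}, at sufficiently early times for each given derivative. In two dimensions, solutions of mean zero are global, depend smoothly on their data, and decay exponentially in every Sobolev norm \cite{CF}. Their derivatives in $\eta$ solve linear equations with exponentially decaying coefficients and sources, and so decay as well. This proves \eqref{eqn:family}, and the smoothness of $F$ follows.

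Finally $F_{22}=\int\overline{(W_{\eta}\cdot e_{2})^{2}}\,dt$. Fix a small $c_{1}\leq c_{0}$. For large $\eta$ there is a time $t_{\eta}\leq t_{*}$ with $g(t_{\eta})=c_{1}a(t_{\eta})$, and $t_{\eta}\to-\infty$ as $\eta\to\infty$. By \eqref{eqn:quadratic} and Lemma \ref{lem:linear}(ii) we have $\|W_{\eta}\cdot e_{2}\|_{L^{2}(\YY)}\geq cg$ for $t\leq t_{\eta}$. Since $\dot g\leq Cag$, we have $g\geq ca(t_{\eta})$ on the interval of length $1/a(t_{\eta})$ which ends at $t_{\eta}$. Therefore $F_{22}(\eta)\geq ca(t_{\eta})\to\infty$.
\endproof

We next replace $U$ by a flow of finite energy. Fix $\tau>0$, and for large $N$ put
\begin{equation}\label{eqn:parameters}
\eps=1/N,\qquad T=\tau N^{2}/100,\qquad A=e^{T},\qquad J=\lceil A\rceil.
\end{equation}
Constants will not depend on $N$. Let $\|f\|_{\mathrm W}=\sum_{l}\int|\hat f(l,k)|\,dk$. The \emph{spectrum} of a function will mean the support of its Fourier transform in $X$.

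\begin{lem}\label{lem:reservoir}
For large $N$ there are real fields $V_{1}$ on $\RR$ and $V$ on $[-T,T]$, which take values in $H^{\infty}$, depend only on $(t,y_{2},X)$ and are annihilated by $\div^{\eps}$, and there is a function $\chi(X)$ with $|\chi|\leq1$, such that:

\textup{(a)} the spectrum of $V$ lies in $|k|\leq1/J$, $\ \|V-V_{1}\|_{5}\leq CA^{-2}$, and $\int_{-T}^{T}\|\N^{\eps}(V)\|_{5}\,dt\leq e^{-2A}$;

\textup{(b)} $|\D^{\gamma}V-\chi\,\D^{\gamma}U|\leq CA^{-3}$ for $|\gamma|\leq8$, and $|\chi-1|\leq CA^{-5}|X|$;

\textup{(c)} $\D_{t}V_{1}=\Delta^{\eps}V_{1}$, and for $t\geq0$
\[\|V_{1}\|_{\mathrm W}\leq Ce^{-t/2},\qquad\|V_{1}\|_{5}\leq CA^{25}e^{-t/2},\qquad\|B^{\eps}(V_{1},V_{1})\|_{5}\leq CA^{-15}e^{-t}.\]
\end{lem}
\proof
Let $L=A^{40}$ and $R=A^{5}$. Choose $\chi_{0}$ with $\chi_{0}(0)=1$ whose Fourier transform is smooth, even, nonnegative and supported in the unit ball. Put
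\[\chi(X)=\chi_{0}(X_{1}/L,X_{2}/R,X_{3}/R),\qquad V_{1}=e^{t\Delta^{\eps}}\PP^{\eps}(\chi\sin y_{2}\,e_{1}).\]
Then $\|\chi\|_{L^{2}}=CA^{25}$. In this proof we write $|f|=\|f\|_{\mathrm W}+A^{-25}\|f\|_{L^{2}}$, which is an algebra norm.

On the Fourier support of $V_{1}$ we have $|\xi_{1}|\leq1/L$ and $|\xi|^{2}=1+O(1/R)$. So $|V_{1}|\leq CA$ on $[-T,T]$ and $|V_{1}|\leq Ce^{-t/2}$ for $t\geq0$. The second and third components of $V_{1}$ obey the same bounds with an extra factor $1/L$. Hence $|B^{\eps}(V_{1},V_{1})|$ is at most $CA^{2}/L$ on $[-T,T]$, and at most $Ce^{-t}/L$ for $t\geq0$. This proves (c). Comparing symbols also gives $\|V_{1}-\chi U\|_{C^{8}}\leq CA(1+T)/R$ on $[-T,T]$.

Define
\[V_{j}(t)=-\sum_{i+i'=j}\int_{-T}^{t}e^{(t-s)\Delta^{\eps}}B^{\eps}(V_{i},V_{i'})\,ds\quad(j\geq2),\qquad V=\sum_{j=1}^{J}V_{j}.\]
The spectrum of $V$ lies in $|k|\leq J/R\leq1/J$. All frequencies which occur in $V_{j}$, $j\leq2J$, satisfy $|\xi_{1}|\leq\kappa:=2J/L$ and $|l|+|k|\leq4J$. For vector fields put
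\[[f]=|f\cdot e_{1}|+\kappa^{-1/2}(|f\cdot e_{2}|+|f\cdot e_{3}|).\]
We claim that if $\div^{\eps}f=0$ and $\Theta=f\otimes g$ has only such frequencies, then
\begin{equation}\label{eqn:bilinear}
[B^{\eps}(f,g)]\leq CJ\kappa^{1/2}[f][g].
\end{equation}
Let $[f]=[g]=1$. The entry $\Theta_{11}$ has norm at most $1$, the entries with exactly one index equal to $1$ have norm at most $\kappa^{1/2}$, and the others have norm at most $\kappa$. So the first component of $f\cdot\nabla^{\eps}g=\div^{\eps}\Theta$ is $O(J\kappa^{1/2})$, and the other two are $O(J\kappa)$. The gradient removed by $\PP^{\eps}$ has Fourier transform of modulus $|\xi^{T}\hat\Theta\xi|/|\xi|$, and is also $O(J\kappa)$. This proves \eqref{eqn:bilinear}.

We have $[V_{1}]\leq CA$ and $2T\leq A$, and $V_{j}$ is a sum of at most $4^{j}$ iterated bilinear expressions in $V_{1}$. Thus on $[-T,T]$
\[[V_{j}]\leq CAq^{j-1}\quad(j\leq J),\qquad q=CA^{2}J\kappa^{1/2}\leq CA^{7/2}L^{-1/2}.\]
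For $j=2$ we have the better bound $|V_{2}|\leq CA^{3}/L$. Hence $|V-V_{1}|\leq CA^{8}/L=CA^{-32}$. Each derivative costs a factor $CJ$, so
\[\|V-V_{1}\|_{5}\leq CA^{-32+25+5}=CA^{-2},\qquad\|V-V_{1}\|_{C^{8}}\leq CA^{-24}.\]
As the derivatives of $\chi$ are $O(1/R)$, this gives (b). Lastly $\N^{\eps}(V)$ is the sum of the terms $B^{\eps}(V_{i},V_{i'})$ with $i,i'\leq J<i+i'$. Its $H^{5}$ norm is at most a fixed power of $A$ times $q^{J-1}$, which completes the proof of (a).
\endproof

Call a real function $\eta$ on $\RR^{3}$ \emph{admissible} if it has compact spectrum and $e^{|X|^{1/2}}\eta\in L^{2}$. For every ball there is a real even function $\vartheta$ such that $\hat\vartheta$ has compact support and equals $1$ on the ball, and $|\vartheta|+|\nabla\vartheta|\leq Ce^{-c|X|^{2/3}}$. It suffices to take $\hat\vartheta$ in the Gevrey class of order $3/2$. Mollifying with such a kernel shows that every real function in $C_{c}^{\infty}$ is a limit in $H^{\infty}$ of admissible functions.

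\begin{lem}\label{lem:seed}
Let $\eta$ be admissible. For large $N$ there is a real field $w$ on $[-T,t_{*}]$ with $\div^{\eps}w=0$ and $\overline w=0$, such that
\begin{gather*}
\|w-\eta\re w^{0}\|_{7}+\|w-\eta\re w^{0}\|_{C^{6}}\leq C\eps e^{-\mu a},\\
\int_{-T}^{t_{*}}\|\D_{t}w-\Delta^{\eps}w+B^{\eps}(V,w)+B^{\eps}(w,V)\|_{5}\,dt\leq e^{-2A}.
\end{gather*}
\end{lem}
\proof
Let the spectrum of $\eta$ lie in $|k|\leq K$, and take $t_{0}=-T$ in Lemma \ref{lem:linear}. For $0\leq j\leq J$ put $m_{j}=\exp((1-j/J)|X|^{1/2})$. Let $\X_{j}$ be the space of functions $v:\RR^{3}\to\X$ with $m_{j}v\in L^{2}(\RR^{3};\X)$ and with spectrum in $|k|\leq K+j/J$. Define $\Y_{j}$ in the same way. The operator $G$, applied at each point $X$, is bounded from $\Y_{j}$ to $\X_{j}$.

Take $\vartheta$ as above with $\hat\vartheta=1$ on $|k|\leq K+1$. On these spaces $\nabla_{X}$ is convolution with a constant multiple of $\nabla\vartheta$. Since $m_{j}(X+Y)\leq m_{j}(X)e^{|Y|^{1/2}}$, it is bounded, uniformly in $j$ and $N$. The frequencies in \eqref{eqn:mode} are $l=\alpha e_{1}+ne_{2}$, and $|l|\geq\alpha$. So the symbol of $\PP^{\eps}$ is a bounded holomorphic function of $\eps k$ on a fixed complex neighbourhood of $0$, uniformly in $n$. Expanding it in a power series shows that $\PP^{\eps}-\PP^{0}$ has norm $O(\eps)$ on $\X_{j}$ and on $\Y_{j}$.

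Put
\[\LL v=\D_{t}v-\Delta^{\eps}v+B^{\eps}(V,\PP^{\eps}v)+B^{\eps}(\PP^{\eps}v,V),\qquad\E=\LL-\LL_{0}.\]
This operator preserves the form \eqref{eqn:mode}, because $V$ does not depend on $y_{1}$ or $y_{3}$. We claim that
\begin{equation}\label{eqn:step}
\|\E v\|_{\Y_{j+1}}\leq C\eps\|v\|_{\X_{j}}\qquad(0\leq j<J).
\end{equation}
Write $V=U+(V-U)$, and recall that $a\geq1$. The difference $\Delta^{\eps}-\Delta_{y}$ is $\eps$ times an operator of first order in $y_{2}$. The terms containing $U$ have order zero in $y_{2}$, and they differ from those in $\LL_{0}$ by operators of size $O(\eps a)$. Both contributions satisfy \eqref{eqn:step}. The terms containing $V-U$ have first order in $y_{2}$, and they enlarge the spectrum by at most $1/J$. By Lemma \ref{lem:reservoir}(b), the derivatives of $V-U$ up to order $8$ are bounded by $CA^{-3}\langle X\rangle$. Since $\langle X\rangle m_{j+1}\leq CJ^{2}m_{j}$, these terms have norm at most $CJ^{2}A^{-3}\leq\eps$. This proves \eqref{eqn:step}.

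Now let $v_{0}=\eta w^{0}$, $v_{j+1}=-G\E v_{j}$ and $v=v_{0}+\dots+v_{J-1}$. Then $\|v_{j}\|_{\X_{j}}\leq C(C\eps)^{j}$ and $\LL v=\E v_{J-1}$, so that $\|\LL v\|_{\Y_{J}}\leq C(C\eps)^{J}$. The pointwise bound in Lemma \ref{lem:linear}(i) gives
\[\Big(\int\|v-v_{0}\|_{(7)}^{2}\,dX\Big)^{1/2}\leq C\eps e^{-\mu a}\]
at each time. Set $w=\re\PP^{\eps}v$. The operator $\LL$ is real and commutes with $\PP^{\eps}$. All the spectra lie in a fixed ball, so derivatives in $X$ are bounded. Both estimates follow for large $N$.
\endproof

\section{The proofs of the main theorems}
Fix $\tau>0$. Let $\K$ be the set of $v\in H$ such that either $T_{v}\leq\tau$, or $S(\tau)v$ is a limit in $\|\cdot\|_{*}$ of elements of $\R_{101\tau/100}$. By Lemma \ref{lem:physical}, $\K$ is closed in $H$ for $\|\cdot\|_{*}$. Theorem \ref{thm:gain} says that $\K=H$.

\begin{lem}\label{lem:release}
For every real $\eta\in C_{c}^{\infty}(\RR^{3})$ the field $v_{\eta}=-\PP\div F(\eta)$ belongs to $\K$.
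\end{lem}
\proof
The map $\eta\mapsto v_{\eta}$ is continuous from $H^{2}$ to $H^{1}$. So it is enough to treat admissible $\eta$, and we may assume that $T_{v_{\eta}}>\tau$. Put $P=W_{\eta(X)}-U$. As $W_{0}=U$, the bounds \eqref{eqn:family} give, for every $m$,
\begin{equation}\label{eqn:P}
\|P-\eta\re w^{0}\|_{m}\leq Ce^{-2\mu a}\quad(t\leq t_{*}),\qquad\|P\|_{m}\leq Ce^{-ct}\quad(t\geq t_{*}).
\end{equation}
We use the parameters \eqref{eqn:parameters} and the fields of Lemmas \ref{lem:reservoir} and \ref{lem:seed}.

First apply Lemma \ref{lem:stability} with $m=5$, $t_{0}=-T$, $r_{0}=0$ and $\tilde u=V+w$. We may take $h=C(A^{-3}+e^{-\mu a})$. The residual $\N^{\eps}(\tilde u)$ consists of $B^{\eps}(w,w)=O(e^{-2\mu a})$ and of terms whose $L^{1}_{t}H^{5}$ norm is at most $2e^{-2A}$. Since $\beta<2\mu<1$ and $a\leq A$, we get $\rho\leq Ce^{-2\mu a}$. So there is a time $t_{\eta}'\leq t_{*}$, independent of $N$, and an $\eps$-solution $u=V+p$ on $[-T,t_{\eta}']$ with
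\begin{equation}\label{eqn:early}
\|p-\eta\re w^{0}\|_{5}\leq C(\eps e^{-\mu a}+e^{-2\mu a}),\qquad\overline p(-T)=0.
\end{equation}

Next fix $t_{1}>0$ and $t'\leq t_{\eta}'$. Apply Lemma \ref{lem:stability} on $[t',t_{1}]$, with $\tilde u=V+\PP^{\eps}P$ and $r_{0}=p(t')-\PP^{\eps}P(t')$. By \eqref{eqn:P} the constant $K$ can be chosen independently of $t'$. By \eqref{eqn:P}, \eqref{eqn:early} and Lemma \ref{lem:consistency},
\[\limsup_{N\to\infty}\ \sup_{[t',t_{1}]}\rho\leq Ce^{-(2\mu-\beta)a(t')}.\]
The right side tends to zero faster than $1/(t_{1}-t')$ as $t'\to-\infty$. Hence for large $N$ the solution $u$ exists up to time $t_{1}$, and $p\to P$ in $H^{5}$, uniformly on compact subsets of $(-\infty,t_{1}]$.

We now integrate \eqref{eqn:mean} from $-T$ to $t_{1}$. On this interval $\|V\|_{C^{5}}\leq Ca$, and \eqref{eqn:early} gives $\|p\|_{5}\leq Ce^{-\mu a}$ at early times. By dominated convergence and Lemma \ref{lem:reservoir}(a),
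\[N\overline p(t_{1})\to-\PP\div\int_{-\infty}^{t_{1}}\overline{(W_{\eta}\otimes W_{\eta}-U\otimes U)}\,dt\qquad\text{in }H^{4}(\RR^{3}).\]
By \eqref{eqn:P} the right side tends to $v_{\eta}$ as $t_{1}\to\infty$. By \eqref{eqn:restriction},
\[\limsup_{N\to\infty}\|N(p-\overline p)(t_{1})^{N}\|_{*}\leq C\|P(t_{1})\|_{5},\qquad\|N(V-V_{1})(t_{1})^{N}\|_{*}\leq CNA^{-2}\to0.\]

Take $t_{1}=n$, and then $N=N_{n}$ sufficiently large. Put
\[v_{n}=Nu(n)^{N},\qquad Z_{n}(t)=NV_{1}(n+N^{2}t)^{N}.\]
We have shown that $\|v_{n}-v_{\eta}-Z_{n}(0)\|_{*}\to0$. The field $v_{n}$ is the final value of a solution of \eqref{eqn:NS} on an interval of length $(T+n)/N^{2}>\tau/100$, so $v_{n}\in\R_{\tau/100}$. Lemma \ref{lem:reservoir}(c) and \eqref{eqn:restriction} give
\begin{gather*}
\int_{0}^{\tau}|Z_{n}|_{0}^{2}\,dt\leq Ce^{-n},\qquad\int_{0}^{\tau}\|\PP\div(Z_{n}\otimes Z_{n})\|_{*}\,dt\leq CNA^{-15},\\
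\|Z_{n}(\tau)\|_{*}\leq CNA^{25}e^{-\tau N^{2}/2}=CNe^{-\tau N^{2}/4}.
\end{gather*}
All three tend to zero. By Lemma \ref{lem:physical}, $S(\tau)v_{n}$ is defined for large $n$ and converges to $S(\tau)v_{\eta}$ in $\|\cdot\|_{*}$. It belongs to $\R_{101\tau/100}$, which proves the lemma.
\endproof

By Lemma \ref{lem:family}, $F(\eta)/|F(\eta)|$ converges along a sequence $\eta\to\infty$ to a symmetric matrix $D$ with $D\neq0$ and $De_{3}=0$. In particular $D$ is not a multiple of the identity. Put
\[\C=\{-\PP\div(\rho D):\ 0\leq\rho\in C_{c}^{\infty}(\RR^{3})\}.\]
This set is closed under addition.

\begin{lem}\label{lem:cone}
We have $\C\subset\K$.
\end{lem}
\proof
Let $\Psi(s,X)$ be real, smooth, $2\pi$-periodic in $s$ and compactly supported in $X$. Apply Lemma \ref{lem:release} to $\eta(x)=\Psi(Nx_{3},x)$. The third row and column of $F$ vanish, so
\[\div F(\eta)=(\div_{X}F(\Psi))(Nx_{3},x).\]
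Letting $N\to\infty$ and using \eqref{eqn:restriction}, we find that
\[-\frac1{2\pi}\PP\div\int_{0}^{2\pi}F(\Psi(s,\cdot))\,ds\in\K.\]

Let $\rho\in C_{c}^{\infty}$ with $0\leq\rho\leq\pi$, and let $\psi\in C_{c}^{\infty}$ equal $1$ on its support. Let $\zeta$ be smooth, with $\zeta=0$ on $(-\infty,0]$ and $\zeta=1$ on $[1,\infty)$. For $\eta_{*}\in\RR$ and $0<\delta<1$ take
\[\Psi(s,X)=\eta_{*}\psi(X)\,\zeta\Big(\frac s\delta\Big)\,\zeta\Big(\frac{\rho(X)+2\delta-s}{\delta}\Big)\qquad(0\leq s\leq2\pi).\]
Since $F(0)=0$,
\[\int_{0}^{2\pi}F(\Psi)\,ds=\rho F(\eta_{*})+2\delta\int_{0}^{1}F(\eta_{*}\psi\,\zeta(s))\,ds.\]
Letting $\delta\to0$ shows that $-\PP\div(\rho F(\eta_{*}))\in\K$ whenever $0\leq\rho\leq1/2$. For a general $\rho\geq0$, apply this to $\rho/|F(\eta_{*})|$ and let $\eta_{*}\to\infty$ along the chosen sequence.
\endproof

\begin{lem}\label{lem:saturation}
Let $v\in H$ satisfy $v+\C\subset\K$. Let $b\neq0$ be a vector which is not an eigenvector of $D$, and let $0\leq\varphi\in C_{c}^{\infty}(\RR^{3})$. Then
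\[v-\PP\div(\varphi^{2}\,b\otimes b)+\C\subset\K.\]
\end{lem}
\proof
The hypothesis is unchanged if we add an element of $\C$ to $v$. So it suffices to show that $v-\PP\div(\varphi^{2}b\otimes b)\in\K$.

Choose an orthonormal basis of $b^{\perp}$ which diagonalises the quadratic form of $D$ on that plane. One of its vectors $\xi$ has $\xi\cdot Db\neq0$, and then the projection of $D\xi$ to $\xi^{\perp}$ is a nonzero multiple of $b$. Rescale $\xi$ so that this projection equals $b$. Choose $\YY$ so that $\xi$ lies in its dual lattice.

Let $g\geq0$ be a smooth $2\pi$-periodic function with mean $\overline g$ and variance $2|\xi|^{2}$. The field
\[v_{N}=v-\PP\div\big(\varphi(x)g(N\xi\cdot x)D\big)\]
lies in $\K$. With $\eps=1/N$ it equals $Nu_{0}^{N}$, where
\[u_{0}=\eps v(X)-\PP^{\eps}\div^{\eps}\big(\varphi(X)g(\xi\cdot y)D\big).\]
We have $N\overline{u_{0}}=v-\overline g\,\PP\div(\varphi D)$, and $u_{0}\to-\varphi\,g'(\xi\cdot y)\,b$ in $H^{5}$ as $N\to\infty$. Let $g_{t}$ solve $\D_{t}g_{t}=|\xi|^{2}g_{t}''$ with $g_{0}=g$. Since $\xi\cdot b=0$, the shear flow $P=-\varphi\,g_{t}'(\xi\cdot y)\,b$ is a $0$-solution. It decays exponentially, and
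\[\int_{0}^{\infty}\overline{P\otimes P}\,dt=\varphi^{2}\,b\otimes b,\]
because the variance of $g_{t}$ has derivative $-2|\xi|^{2}\overline{(g_{t}')^{2}}$.

Fix $t_{1}>0$. By Lemmas \ref{lem:stability} and \ref{lem:consistency}, with $\chi=0$ and $V^{\eps}=0$, the $\eps$-solution $u$ with $u(0)=u_{0}$ exists on $[0,t_{1}]$ for large $N$, and converges there to $P$ in $H^{5}$. By \eqref{eqn:mean},
\[N\overline u(t_{1})\to v-\overline g\,\PP\div(\varphi D)-\PP\div\int_{0}^{t_{1}}\overline{P\otimes P}\,dt\qquad\text{in }H^{4}(\RR^{3}).\]
By \eqref{eqn:restriction} the oscillating part satisfies $\limsup\|N(u-\overline u)(t_{1})^{N}\|_{*}\leq C\|P(t_{1})\|_{5}$. Take $t_{1}=n$ and then $N=N_{n}$ sufficiently large. We obtain times $s_{n}=n/N_{n}^{2}\to0$ such that
\[S(s_{n})v_{N_{n}}\to v':=v-\overline g\,\PP\div(\varphi D)-\PP\div(\varphi^{2}b\otimes b)\]
in $\|\cdot\|_{*}$. If $T_{v'}>\tau$, then Lemma \ref{lem:physical} shows that $S(\tau)v_{N_{n}}$ is defined for large $n$ and converges to $S(\tau)v'$ in $\|\cdot\|_{*}$. Thus $v'\in\K$. Finally, by concentrating $g$ near a point we can make $\overline g$ arbitrarily small without changing the variance, and $\K$ is closed.
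\endproof

\proof[Proof of Theorem \ref{thm:gain}]
The eigenvectors of $D$ form a set of measure zero. So there is an orthonormal basis $f_{1},f_{2},f_{3}$ such that none of the nine vectors $f_{i}$ and $f_{i}\pm f_{j}$, $i<j$, is an eigenvector. Call them $b_{1},\dots,b_{9}$. The matrices $b_{j}\otimes b_{j}$ span the symmetric matrices, and their sum is $5I$.

Let $\Sigma$ be a smooth, compactly supported field of symmetric matrices. Write $\Sigma=\sum\rho_{j}b_{j}\otimes b_{j}$ with $\rho_{j}\in C_{c}^{\infty}$. Let $0\leq\psi\in C_{c}^{\infty}$ equal $1$ on the supports of the $\rho_{j}$, and put $\varphi_{j}=\psi(C+\rho_{j})^{1/2}$ with $C$ large. Then
\[\sum_{j}\varphi_{j}^{2}\,b_{j}\otimes b_{j}=\Sigma+5C\psi^{2}I,\]
and the last term is annihilated by $\PP\div$. Starting from Lemma \ref{lem:cone} and applying Lemma \ref{lem:saturation} nine times, we get $-\PP\div\Sigma\in\K$.

These fields are dense in $H$ for the norm of $H^{1}$. Indeed, if $v\in H$ and $\hat v\in C_{c}^{\infty}(\RR^{3}\setminus\{0\})$, then $v$ is the divergence of the symmetric Schwartz field $\nabla\Delta^{-1}v+(\nabla\Delta^{-1}v)^{T}$. Since $\K$ is closed, $\K=H$.
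\endproof

\proof[Proof of Theorem \ref{thm:density}]
The sets $\R_{\tau}$ decrease as $\tau$ increases. By Theorem \ref{thm:gain}, their closures in $H$ for $\|\cdot\|_{*}$ are therefore all equal. This common closure contains $S(t)v$ for every $v\in H$ and every small $t>0$, so it is the whole of $H$. Given $v\in H$, take $v_{n}\in\R_{\tau}$ with $\|v_{n}-v\|_{*}\to0$. For small $t>0$, Lemma \ref{lem:physical} shows that the fields $S(t)v_{n}\in\R_{\tau}$ converge to $S(t)v$ in $H$. Letting $t\to0$, we see that $\R_{\tau}$ is dense in $H$.

We pass to ancient solutions by the Mittag-Leffler argument \cite{Esterle}. The sets $O_{n}=\{v\in H:T_{v}>n\}$, $n\geq0$, are open in the Fr\'echet space $H$. So each has a complete metric $d_{n}$ which induces its topology. The map $S(1):O_{n+1}\to O_{n}$ is continuous, and its range $\R_{1}\cap O_{n}$ is dense. Given $v_{0}=v$ and $\delta>0$, we can therefore choose $v_{n+1}\in O_{n+1}$ inductively so that
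\[d_{k}\big(S(n+1-k)v_{n+1},\,S(n-k)v_{n}\big)<2^{-n}\delta\qquad(0\leq k\leq n).\]
For each $k$ the sequence $S(n-k)v_{n}$ converges to some $u_{k}\in O_{k}$. We have $S(1)u_{k+1}=u_{k}$ and $d_{0}(u_{0},v)\leq2\delta$. The formula $u(t)=S(t+k)u_{k}$, for $-k\leq t\leq0$, defines a solution in $C((-\infty,0];H)$ with $u(0)=u_{0}$. Since $\delta$ is arbitrary, the theorem follows.
\endproof

\end{document}
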